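\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\newcommand{\p}{\partial}
\newcommand{\D}{\langle D\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Yin}{Y^{\mathrm{in}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
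\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Random gravitational waves]
{Random gravitational waves and the reverse Burnett conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth globally hyperbolic solution of the four dimensional
Einstein--massless Vlasov system, with locally compact momentum support, is on
each compact set a limit of smooth vacuum metrics, uniformly and weakly in
$W^{1,8}$. No symmetry or smallness is assumed, and the null geodesics may have
conjugate points. The vacuum metrics evolve from random initial data.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

This paper concerns the closure of the set of vacuum spacetimes. If Ricci-flat
Lorentzian metrics converge uniformly, while their first derivatives converge
only weakly, then the limit can have a nonzero Ricci tensor. Lott \cite{Lott}
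found this backreaction in the rescaling limits of expanding $T^2$-symmetric
vacuum spacetimes, and asked about the energy conditions that such limits obey.
The underlying problem is to say which spacetimes are limits of vacuum
spacetimes.

Burnett \cite{Burnett} proposed an answer. Let $f \ge 0$ be a function on the
bundle of nonzero future-directed null covectors of $(M,g)$. The pair $(g,f)$
solves the {\em Einstein--massless Vlasov system} if $f$ is invariant under the
geodesic flow and
\begin{equation} \label{EV}
\Ric(g) = T_f, \qquad T_f = \int f \: \xi \otimes \xi,
\end{equation}
where we integrate over each null cone with its Lorentz invariant measure.
Burnett conjectured that high-frequency limits of vacuum spacetimes solve this
system and that, conversely, every sufficiently regular solution is such a limit.
For the first half, see \cite{GW,GT,HL1,HL2} and the survey \cite{HL3}. The second
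half is the {\em reverse Burnett conjecture}. We prove it for smooth solutions,
in the following form.

\begin{theorem} \label{main}
Let $(M,g)$ be a smooth connected orientable globally hyperbolic spacetime of
dimension four. Suppose that $(g,f)$ solves the Einstein--massless Vlasov system,
where $f$ is smooth and has compact support over each compact subset of $M$.
Let $U \subset M$ be open with compact closure. Then there is a $C < \infty$ so
that for all small $\la > 0$, there is a smooth Lorentzian metric $g_\la$ on $U$
with
\[
\Ric(g_\la) = 0, \qquad \|g_\la - g\|_{C^0(U)} \le C \la^{5/8}, \qquad
\|g_\la - g\|_{W^{1,8}(U)} \le C.
\]
\end{theorem}

Thus $g_\la \to g$ uniformly and weakly in $W^{1,8}$. Taking an exhaustion of
$M$, one sees that $(M,g)$ is a pointed $C^0$-limit of vacuum spacetimes in the
sense of \cite{Lott}. The convergence is stronger than that in the formulations
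of the conjecture in \cite{HL4,Touati}, which ask for uniform and weak $H^1$
convergence. It is weaker than Burnett's original requirement of a pointwise
bound on the first derivatives. We do not obtain that bound.

The closest earlier results are the following. Huneau and Luk treated small
$U(1)$-symmetric solutions, first with finitely many null dusts \cite{HL0} and
then with a Vlasov field \cite{HL4}. Without symmetry, Luk and Rodnianski treated
two null dusts, locally in a double null foliation \cite{LR}, and Touati treated
finitely many small null dusts \cite{Touati}. The case of a Vlasov field without
symmetry is posed as an open problem in \cite{HL4,Touati}. All of these
constructions rest on smooth optical functions, and so they stop at a caustic.
For a large solution, caustics cannot be avoided by a better choice of optical
functions, since a null geodesic with conjugate points in its interior lies on no
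smooth null hypersurface. This is the situation for the geons of Brill and Hartle
\cite{BH}; see Example \ref{geon}.

We do not use optical functions to build the waves. The initial perturbation is,
to leading order, a Gaussian superposition of gravitational waves with wavelength
and amplitude $\la$, whose power spectrum is $f$. Such a field does not focus
under a linear evolution, since energy estimates alone bound its pointwise
variance. The geometry of light cones enters only on short time intervals.

The difficulty is that a change of size $\la$ in the slowly varying part of the
metric shifts the phases of the waves by order one, while that part of the metric
is itself produced by the waves. We write $g_\la = g + Y + r$, where $Y$ is the
oscillating part and is a functional of the remainder $r$. There are three main
steps.
\begin{itemize}
\item With $r$ frozen, the interaction of the frequencies somewhat above
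$\la^{-1/2}$ is a contraction, with high probability. This determines $Y$.
No null condition is used.
\item Although $Y$ is very sensitive to $r$, its expected stress-energy tensor is
not. Up to an error of size about $\la$, it differs from $T_f$ by at most a
constant times the energy norm of $r$.
\item The field $Y$ is holomorphic in $r$, and the estimates for it hold in very
high moments. A change of measure then makes them valid for all relevant $r$ at
once, including the true remainder, which is random.
\end{itemize}

Several ideas come from other subjects. Random operator bounds for dispersive
equations go back to Bourgain \cite{Bourgain}. Putting the low frequencies into
the linear propagator follows Bringmann \cite{Bringmann} and Deng, Nahmod and Yue
\cite{DNY}. Lemma \ref{diag} is a wave equation analog of the collapsing estimates
in \cite{CHP,KM}. Lemma \ref{loop} is in the spirit of the derivations of Vlasov
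equations from Hartree equations, as in \cite{LS}. The change of measure in Lemma
\ref{unif} is related to PAC-Bayesian bounds in statistics \cite{Catoni}.

Section \ref{sec2} reduces the theorem to a Cauchy problem on a closed manifold,
and fixes notation. Section \ref{sec3} contains the linear and bilinear estimates.
The random waves are introduced in Section \ref{sec4}, and the constraint
equations are solved in Section \ref{sec5}. We construct $Y$ in Section
\ref{sec6} and prove Theorem \ref{main} in Section \ref{sec7}. Section
\ref{sec8} has an example and some open problems.

\section{The reduced equations} \label{sec2}

In this section we set up the Cauchy problem and collect the probabilistic
inequalities that we will need.

\subsection{Reduction to a closed Cauchy surface}

By \cite{BS}, we can write $M = \R \times \Sigma_0$ and
$g = -\alpha^2 dt^2 + \gamma(t)$. Choose a relatively compact open set
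$U' \supset \overline{U}$, and reparametrize $t$ so that
$\overline{U'} \subset \{0<t<1\}$. The set
$J = J^-(\overline{U'}) \cap \{t \ge 0\}$ is compact. Embed a neighborhood of its
projection to $\Sigma_0$ in a closed connected orientable manifold $\Sigma$, and
extend $\alpha$ and $\gamma$ to $[0,1] \times \Sigma$. Cut off $f|_{t=0}$ outside
of $J$, and propagate it by the geodesic flow. This does not change $(g,f)$ over
$J$, so $\Ric(g) - T_f$ is a smooth tensor that vanishes on $J$. We can assume
that $f \not\equiv 0$.

Put $\widetilde g = g + \Psi$ and
$V^c = \widetilde g^{ab}(\widetilde\Gamma - \Gamma)^c_{ab}$. Let $G$ denote the
Einstein tensor. We will solve
\begin{equation} \label{red}
\Ric(\widetilde g) - \tfrac12 {\mathcal L}_V \widetilde g = \Ric(g) - T_f
\end{equation}
on $[0,1] \times \Sigma$, with data at $t=0$ that satisfy
\begin{equation} \label{con}
\Psi(\p_t, \cdot) = 0, \qquad
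G(\widetilde g)(\p_t,\cdot) = (G(g) - T_f)(\p_t,\cdot), \qquad V = 0.
\end{equation}
If $\Psi$ is uniformly small then the $\widetilde g$-causal past of
$\overline{U}$ lies in $J$. There, (\ref{red}) and (\ref{con}) are the reduced
vacuum equations and the vacuum constraints. The usual propagation of the gauge
condition then gives $\Ric(\widetilde g) = 0$ on $U$.

We trivialize tensors using $\p_t$ and a global frame of $\Sigma$. The symbol
$\p$ stands for any of these four vector fields, and $\p^2$ stands for a
{\em spatial} derivative of $\p$. After division by $\widetilde g^{00}$, equation
(\ref{red}) becomes
\begin{equation} \label{eq}
\p_t^2 \Psi = a(\Psi) \p^2 \Psi + F_2(\Psi)(\p\Psi,\p\Psi) + F_1(\Psi)\p\Psi
+ F_0(\Psi).
\end{equation}
The coefficients are smooth in $(t,x)$ and rational in $\Psi$, and those in $a$
are scalars. Let $P = \p_t^2 - a(0)\p^2 - \ldots$ be the linearization at
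$\Psi = 0$. Up to terms of order zero, it is a multiple of the covariant wave
operator $\nabla^a\nabla_a$ of $g$.

By a {\em quadratic term} we mean a symmetric bilinear expression $n(v,v')$ which
is a sum of products $c(t,x) \, \p^i v \, \p^j v'$, with $i+j \le 2$ and $c$
smooth. Let $N$ be the quadratic term obtained by expanding the first three terms
on the right of (\ref{eq}) at $\Psi = 0$.

\subsection{Conventions}

Let $\D = (1+\nabla^*\nabla)^{1/2}$ be defined on functions using $\gamma(0)$,
and let it act componentwise. Put $S_\mu = \chi(\D/\mu)$, where $\chi$ is one on
$[0,1]$ and is supported in $[0,2)$. For $\mu = 1,2,4,\ldots$, put
$\Delta_\mu = S_\mu - S_{\mu/2}$. We write $L^2L^\infty$ for
$L^2([0,1];L^\infty(\Sigma))$, and so on.

The {\em state} of a function $v$ is the pair $(v, \D^{-1}\p_t v)$. Norms of
perturbations of the metric are always norms of their states, so that
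$\|v\|_{H^1}$ is the energy norm. Norms of source terms have their usual meaning.
We allow states whose two components are unrelated. The second component then
supplies the time derivative in $\p v$. For $s \in \{8,\infty\}$, put
\[
|v|_s = \la^{-1}\|v\|_{L^s} + \la^3 \|\D^4 v\|_{L^s}.
\]
Derivatives of $v$ of order $j \le 3$ have $L^s$-norm $\ls \la^{1-j}|v|_s$. Also,
\begin{equation} \label{bern}
\|\Delta_\mu v\|_{L^s} \ls \la(1+\la\mu)^{-4}|v|_s, \qquad
\|v\|_{L^\infty} \ls \la^{5/8}|v|_8.
\end{equation}

Fix a large absolute integer $k_0$, which bounds the number of derivatives of the
coefficients that are used in Section \ref{sec3}. Put $\delta = 10^{-4}/k_0$.
The number $\eta > 0$ will be small in terms of $\delta$. We write $A \ls B$ if
$A \le C'B$ with $C'$ independent of $\la$. We write
\[
A \lx B \quad \text{if} \quad A \ls \la^{-C\eta} B
\]
with $C$ independent of $\la$ and $\eta$. A quantity is {\em negligible} if it is
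$O(\la^\infty)$ in every $H^\sigma$, and we drop such quantities without comment.
Put
\[
\mu_* = \la^{-\frac12-\delta}, \qquad \Pi = 1 - S_{\mu_*}, \qquad
\cI = [\la^\eta\mu_*, \la^{-1-\eta}], \qquad \Lambda = \la^{-1-2\eta}, \qquad
q = \la^{-2/3}.
\]
With $c>0$ small and fixed, we use the truncated paraproduct
\[
T_\rho v = \sum_{\mu \le \Lambda} (S_{c\mu}\rho)\,\Delta_\mu v.
\]
It is bounded on every $H^\sigma$ by $C\|\rho\|_{L^\infty}$, and it obeys the
paradifferential calculus uniformly in $\Lambda$ \cite{Taylor}. We write $\Op$ for
semiclassical quantization with parameter $\la$ \cite{Zworski}. A semiclassical
operator is {\em localized} if its symbol is bounded with all derivatives and is
supported in a fixed compact subset of $T^*\Sigma - 0$.

\subsection{Gaussian inequalities}

Let $\omega \in \R^d$ be a standard Gaussian vector on a probability space
$\Omega$, where $d \ls \la^{-3}$. A {\em field} is a polynomial in $\omega$, of
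degree bounded independently of $\la$, with values in a normed space. Its
derivative in $\omega$ is $DF$, and $\|DF\|_{\cH}$ is the operator norm from
$\R^d$ to $\cH$. A negligible field may carry a factor $(1+|\omega|)^C$.
If $F$ is centered, with values in a Hilbert space $\cH$, its {\em weak norm} is
\[
[F]_{\cH} = \sup_{\|\phi\|=1} \left(\E|\langle F,\phi\rangle|^2\right)^{1/2}.
\]
For an operator $Z$, and for the Hilbert tensor product, one has
\begin{equation} \label{hs}
\E\|ZF\|^2 \le \|Z\|_{HS}^2 [F]_{\cH}^2, \qquad
\|\E \, F' \otimes F\|_{\cH'\otimes\cH} \le \|F'\|_{L^2(\Omega;\cH')}[F]_{\cH}.
\end{equation}

We use the Poincar\'e inequality $[F]^2 \le \sup_\phi \E|DF^*\phi|^2$. We also use
hypercontractivity, by which any two fixed moments of the norm of a field are
comparable \cite{Bogachev}. Pisier's inequality \cite[Theorem 2.2]{Pisier1} says
that in any normed space, every moment of $F - \E F$ is at most $\pi/2$ times the
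same moment of $DF(\omega)\omega'$, where $\omega'$ is an independent copy of
$\omega$. It has two consequences. Let $\fp$ be a seminorm on $\cH$ of norm
$\|\fp\|$, let ${\mathcal G}$ be white noise on $\cH$, and let $F$ be centered.
Then for all $s \ge 2$, with absolute constants,
\begin{align}
\|\fp(F)\|_{L^s(\Omega)} & \ls \big\| \|DF\|_{\cH} \big\|_{L^s(\Omega)}
\left(\E \, \fp({\mathcal G}) + \sqrt{s}\,\|\fp\|\right), \label{G1} \\
\|\fp(F)\|_{L^s(\Omega)} & \ls \E \, \fp(F) + \sqrt{s}\,\|\fp\| \,
\big\| \|DF\|_{\cH} \big\|_{L^s(\Omega)}. \label{G2}
\end{align}

We say that a bound holds {\em in high moments} if it holds in $L^{Cq}(\Omega)$
for every fixed $C$. A maximum over $\la^{-C}$ quantities costs a constant factor
in high moments. For fields it costs $\la^{-\eta}$ in a fixed moment. The same
goes for a supremum over a parameter, on which the field depends H\"older
continuously with a constant polynomial in $\la^{-1}$.

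Finally, let $Z$ be a centered Gaussian operator between Hilbert spaces. Suppose
that $\E\|Zv\|^2$ and $\E\|Z^*v\|^2$ are at most $A^2$ for all unit vectors $v$,
and that $\E\|Z\|_{HS}^2 \ls \la^{-C}A^2$. The noncommutative Khintchine
inequality \cite[Section 9.8]{Pisier2}, in the Schatten class of exponent
$1/\eta$, gives
\begin{equation} \label{nck}
\E\|Z\| \lx A.
\end{equation}

\section{Linear and bilinear estimates} \label{sec3}

\subsection{Frozen backgrounds}

Let $u$ be a continuous complex state on $[0,1]$, with spectrum in
$\{\D \le 2/\la\}$. Let $\theta$ lie in a fixed finite dimensional complex vector
space, to be specified in Section \ref{sec5}. Let $\cD$ be the set of pairs
$(u,\theta)$ such that
\begin{equation} \label{dom}
|\theta| + \|u\|_{L^\infty L^\infty} < \la^{2/3}, \qquad
\|\p u\|_{L^2L^\infty} < \la^\delta,
\end{equation}
and such that the first component of $u$ is $u_0 + u_1$, where $u_0$ is smooth
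and real, and
\begin{equation} \label{dom2}
\|u_0\|_{C^{k_0}([0,1]\times\Sigma)} < \la^{4/5}, \qquad
\|u_1\|_{L^2L^\infty} < \la^{1+\delta}.
\end{equation}
The set $\cD$ is open and convex. All estimates below are uniform on $\cD$. Put
\[
\rho(u) = a(u) - a(0), \qquad \beta(u) = 2F_2(u)(\p u,\cdot) + F_1(u) - F_1(0),
\]
\[
P_u = P - T_{\rho(u)}\p^2 - T_{\beta(u)}\p.
\]
Let $\cU(t)$ be the propagator of $P_u$ on states, starting at time zero. Let
$RF$ be the solution of $P_u v = F$ with zero data.

For every $\sigma \in \R$, the operators $\cU(t)^{\pm1}$ are uniformly bounded on
$H^\sigma$. Indeed, $\rho(u_0)$ is real and small in $C^1$, so the
paradifferential energy estimate applies to $P - T_{\rho(u_0)}\p^2$. The other
terms perturb the generator by an operator whose norm on $H^\sigma$, integrated
in time, is $\ls \Lambda\la^{1+\delta} + \la^\delta \le 1$.

Put $b = \frac12 + \eta$. As in \cite[Section 2.6]{Tao}, define Hilbert spaces
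$X^\sigma$ by
\[
\|v\|_{X^\sigma} = \|\cU(t)^{-1}v(t)\|_{H^b([0,1];H^\sigma)}, \qquad X = X^{1/2}.
\]
Then $X^\sigma \subset L^\infty H^\sigma$, and
\begin{equation} \label{duh}
\|RF\|_{X^\sigma} \ls \|\cU^{-1}(0,\D^{-1}F)\|_{H^{b-1}H^\sigma}
\ls \|F\|_{L^2H^{\sigma-1}}.
\end{equation}
When $u=0$ we write $R_0$ and $X_0^\sigma$.

\subsection{Restriction to the diagonal}

Put $P' = P - \rho(u_0)\p^2$. A {\em half-wave propagator} is the unitary
propagator of a self-adjoint first order classical pseudodifferential operator,
whose principal symbol is one of the two characteristic roots of $P'$.

\begin{lemma} \label{diag}
Let $U_1$ and $U_2$ be half-wave propagators, and let $\nu_1 \le \nu_2$. The map
\[
\phi_1 \otimes \phi_2 \longmapsto
\Delta_\mu \left( \Delta_{\nu_1}U_1(t)\phi_1 \cdot \Delta_{\nu_2}U_2(t)\phi_2 \right),
\]
from the Hilbert tensor product $L^2 \otimes L^2$ to $L^2L^2$, has norm
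$\ls \nu_1 (\nu_2/\mu)^{1/2}\log(2\nu_2)$.
\end{lemma}

\begin{proof}
If $\mu \gg \nu_2$ then the norm is $O(\mu^{-\infty})$, so suppose that
$\mu \ls \nu_2$. By unitarity, it is enough to work on a time interval of fixed
small length. Compose the map with its adjoint. At times $(t,t')$, the result is
$\Delta_\mu Z \Delta_\mu$, where $Z$ has kernel $K_1(x,y)K_2(x,y)$ and $K_j$ is
the kernel of $\Delta_{\nu_j}U_j(t)U_j(t')^*\Delta_{\nu_j}$. Put $\tau = |t-t'|$.

The number $K_1(x,y)$ is the inner product of a vector depending on $x$ with a
vector depending on $y$, both of norm $\ls \nu_1^{3/2}$. As $K_2$ is the kernel
of a bounded operator, $\|Z\| \ls \nu_1^3$. We use this when $\tau\nu_1 \le 1$.

If $\tau\nu_1 > 1$, rescale lengths by $\tau^{-1}$. Since the time interval is
short, the pairs $(x,y)$ joined by a null geodesic form a smooth hypersurface
$\{\varphi=0\}$ close to $\{|x-y|=1\}$, and its conormal bundle is locally a
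canonical graph. The Lax parametrix, and stationary phase in the angular
variables, give
\[
\tau^3 K_j = \int_\R e^{is\varphi(x,y)} b_j(x,y,s) \, ds,
\]
modulo a kernel that is uniformly smooth and rapidly decreasing. Here $b_j$ is a
symbol of order one, supported in $|s| \sim \tau\nu_j$. The convolution
$b_1 * b_2$ is a symbol of order zero and size $(\tau\nu_1)^2(\tau\nu_2)$. It
defines a Fourier integral operator of order $-1$, which is bounded from $L^2$ to
$H^1$ \cite[Chapter 6]{Sogge}. Undoing the rescaling,
\[
\|\Delta_\mu Z\Delta_\mu\| \ls \frac{\nu_1^2\nu_2}{1+\tau\mu}.
\]
The terms with a smooth factor contribute $O(\tau^{-3})$, which is no larger.
The lemma follows from Schur's test in $(t,t')$.
\end{proof}

We now pass from half-waves to the spaces $X^\sigma$, for $|\sigma| \le 4$. Let
$\mu \le \la^{-1-\eta}$. The truncation at $\Lambda$ is invisible at frequency
$\mu$. Hence $\mu^\sigma\Delta_\mu\cU(t)$ solves the first order system for $P'$,
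with an error whose norm from $H^\sigma$ to $L^2$ has a bounded time integral.
Diagonalize this system modulo bounded operators. By Duhamel's formula, each
component is then an integral of half-wave propagators, cut off sharply in time,
against an operator-valued measure of bounded variation. This remains true after
applying a pseudodifferential operator of order zero. It is also true for the
transposed system. Finally, since $b > \frac12$, an element of $X^\sigma$ or of
$X^\sigma\otimes X^{\sigma'}$ is an absolutely convergent integral of free
solutions multiplied by characters in time.

It follows that estimates for half-waves transfer to these spaces. The Strichartz
estimates \cite{MSS} give
\begin{equation} \label{str}
\|\Delta_\mu v\|_{L^2L^\infty} \ls \mu^{1+\eta-\sigma}\|v\|_{X^\sigma}.
\end{equation}
For $X_0^\sigma$ this holds for all $\mu$. If $n$ is a quadratic term and
$\nu_1 \le \nu_2$ lie in $\cI$, then Lemma \ref{diag} gives
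\begin{equation} \label{tens}
\left\| \Delta_\mu n(\Delta_{\nu_1}\cdot,\Delta_{\nu_2}\cdot)
\right\|_{X^\sigma\otimes X^{\sigma'} \to L^2L^2}
\lx \mu^{-\frac12}\nu_1^{1-\sigma}\nu_2^{\frac52-\sigma'}.
\end{equation}
On $X \otimes X$, the right-hand side is $\lx \la^{-5/2}\mu^{-1/2}$.

\begin{lemma} \label{tri}
Let $\nu,\nu' \in \cI$, $\mu \le \la^{-1-\eta}$ and $0 \le \sigma \le 3$. Regard
\[
\mu^{\frac12-\sigma} R\Delta_\mu n(\Delta_\nu\cdot,\Delta_{\nu'}\cdot)
\]
as a trilinear form on $X \times X \times (X^\sigma)^*$, whose arguments carry
the frequencies $\nu$, $\nu'$ and $\mu$. Its norm is $\lx \la^{-3/2}$. If one
argument is a fixed unit vector and carries the frequency $\nu_0$, then the
Hilbert--Schmidt norm in the other two is $\lx \la^{-5/2}/\nu_0$.

If $\mu \ls \mu_*$ then the same holds with $R_0$ and $X_0^\sigma$ in place of
$R$ and $X^\sigma$, and with the source cut off to a time interval.
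\end{lemma}

\begin{proof}
By (\ref{duh}) and duality, we must integrate $n(\Delta_\nu v,\Delta_{\nu'}v')$
against $\Delta_\mu\phi$. Here $\phi$ is related to the transposed system as an
element of $X$ is related to $\cU$, except that its time regularity is $1-b$.
Suppose first that it is $b$. Put the fixed factor in $L^2L^2$, and apply Lemma
\ref{diag} to the other two, of frequencies $\nu_1 \le \nu_2$. We get the
Hilbert--Schmidt bound
\[
\nu_{\max}^2 (\nu_0\nu_1\nu_2)^{-1/2} \, \nu_1 (\nu_2/\nu_0)^{1/2}
= \nu_{\max}^2 \nu_1^{1/2}/\nu_0,
\]
up to a logarithm. This gives the second claim. Choosing $\nu_0 = \nu_{\max}$
gives the first. If $\phi$ has time regularity zero then the same norms are
$O(\la^{-C})$, by Bernstein's inequality. Interpolation to the regularity
$1-b = b - 2\eta$ therefore costs a factor $\la^{-C\eta}$.

For the last statement, $P - P'$ is a bounded perturbation of the first order
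system at frequencies $\ls \mu_*$, because $\mu_*\la^{4/5} \le 1$. The time cutoff
can be put on the fixed factor.
\end{proof}

\subsection{Random sources}

From now on, the arguments of a quadratic term have frequencies in $\cI$, and
operator norms on $X$ are taken on such arguments.

\begin{lemma} \label{rand}
Let $\mu$ and $\sigma$ be as in Lemma \ref{tri}.
\begin{enumerate}
\item Let $Y$ be a centered field with $\|DY\|_X \ls \la^2$ in high moments. Then,
in high moments,
\[
\|R\Delta_\mu n(Y,\cdot)\|_{X \to X^\sigma}
\lx \mu^{\sigma-\frac12}\left(\la^{-1/2}\mu^{-1} + \la^\delta\right).
\]
\item Let $F$ be a centered field with $[\Delta_\mu F]_{L^2L^2} \le A$ and
$\E\|F\|_{L^2L^2}^2 \ls \la^{-C}A^2$. Then
$\|R\Delta_\mu F\|_{L^2(\Omega;X^\sigma)} \lx A\mu^{\sigma+\frac12}$.
\end{enumerate}
Both statements have the variants in the last sentence of Lemma \ref{tri}.
\end{lemma}

\begin{proof}
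(1) Apply (\ref{G1}) to the seminorm
$\fp(Y) = \mu^{\frac12-\sigma}\|R\Delta_\mu n(Y,\cdot)\|$. By Lemma \ref{tri},
$\|\fp\| \lx \la^{-3/2}$. Pointwise evaluation at frequencies in $\cI$ is a
functional of norm $O(\la^{-C})$ on $X$, so the full Hilbert--Schmidt norm of the
trilinear form is $O(\la^{-C})$. Then (\ref{nck}) and Lemma \ref{tri} give
$\E\,\fp({\mathcal G}) \lx \la^{-5/2}(\mu^{-1} + \mu_*^{-1})$. The claim follows,
as $\la^2\sqrt{q}\,\la^{-3/2} = \la^{1/6}$.

(2) Expand the middle term of (\ref{duh}) in a Fourier series on $[0,1]$. The
map that sends a source of frequency $\mu$ to the $j$-th coefficient has
Hilbert--Schmidt norm $\ls \mu^{\sigma-1}\mu^{3/2}$. By (\ref{hs}), the terms with
$|j| \le \la^{-C'}$ contribute at most a constant times
$A^2\mu^{2\sigma+1}\sum (1+|j|)^{2b-2} \lx A^2\mu^{2\sigma+1}$ to the expected
square of the norm. For large $C'$, the other terms are controlled by
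$\E\|F\|^2$.
\end{proof}

\section{Random gravitational waves} \label{sec4}

In this section we define the linear random wave and compute its expected
stress-energy tensor on a frozen background.

Let $\xi_0^\pm(t,x,\xi)$ be the characteristic roots of $P$, labelled so that
$\xi_0^+dt + \xi$ is future-directed. This identifies $f$ at time $t$ with a
compactly supported function on $T^*\Sigma - 0$. The corresponding eigenvectors of
the first order system are $\epsilon_\pm = (1, i\xi_0^\pm/|\xi|_{\gamma(0)})$.
At $t=0$, let $\pi(x,\xi)$ be the orthogonal projection onto the spatial
symmetric tensors that are tracefree and annihilate $\xi$.

Take a circular complex Gaussian section of $\operatorname{Sym}^2T^*\Sigma$,
whose covariance is a nonnegative (anti-Wick) quantization of $c_* f$ times the
identity. Here $c_*(x,\xi)>0$ is a normalizing factor to be chosen below. Apply a
smooth spectral cutoff to $\D \sim \la^{-1}$, equal to one near the support of
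$f$, and call the result $\psi$. It is a linear function of a standard Gaussian
vector $\omega \in \R^d$ with $d \ls \la^{-3}$. Define a state at $t=0$ by
\begin{equation} \label{w}
w = \la^{5/2}\re \Op(\epsilon_+\pi)\psi,
\end{equation}
where the symbol is cut off away from the frequencies of $\psi$. Put
$h(t) = \cU(t)w$. For all $\sigma \in \R$,
\begin{equation} \label{Dh}
\|Dh(t)\|_{H^\sigma} + \|Dh\|_{X^\sigma} \ls \la^{\frac52-\sigma}.
\end{equation}
In particular, $h$ has frequencies in $[\la^{-1+\eta},\la^{-1-\eta}]$.

Suppose that $u$ is real, and let $\cA$ be the generator of $\cU$. The covariance
operator $C(t)$ of $h(t)$ satisfies
\begin{equation} \label{cov}
\p_t C = \cA C + C\cA^*.
\end{equation}
We recall what linear geometric optics says when $u=0$; see \cite{GMMP,Zworski}.
There is an approximate solution $\la^5\Op(c_0 + \la c_1)$ of (\ref{cov}), whose
error and initial discrepancy are $\la^6$ times localized operators. Here
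\[
c_0 = \sum_\pm \epsilon_\pm\epsilon_\pm^* \otimes A_\pm(t,x,\xi),
\]
and $c_1$ cancels the terms that couple the two roots. Since $P$ is a covariant
wave operator, the transport equations for $A_\pm$ say that polarizations are
parallel along null geodesics and that the intensity obeys the Vlasov equation.
They are equations on phase space, and are not affected by conjugate points.

Hence for $u=0$ and any quadratic term $n$, we have
$\E \, n(h,h) = \overline{n} + O(\la)$, with $\overline{n}$ smooth and independent
of $\la$. It is an integral of the averages of $n$ over plane waves
$\la A\cos(\xi\cdot x/\la)$, where $\xi$ is now a null covector, $A$ is tracefree
and $A(\xi,\cdot) = 0$. These conditions, and $|A|_g^2$, are preserved by parallel
transport. On such a wave the linear parts of $\Ric$ and $V$ vanish to leading
order. The quadratic part of ${\mathcal L}_V\widetilde g$ is then a derivative,
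and has average zero. By Isaacson's formula \cite{Isaacson}, the quadratic part of
$\Ric$ has average $-\frac18|A|_g^2\,\xi\otimes\xi$. We choose $c_*$ so that the
resulting intensity is $f$ at $t=0$. It is then $f$ at all times. Thus the
quadratic parts of $\Ric$ and $G$ both have leading expectation $-T_f$, and
\begin{equation} \label{isaac}
\overline{N} = -F_0(0).
\end{equation}

Call $u$ {\em physical} if it is the state of a real function. For such $u$, put
\[
\ell(t) = \la + \sup_{s \le t}\|u(s)\|_{H^1}.
\]
It will be important that the first estimate below has no loss in $\la$.

\begin{lemma} \label{loop}
Let $(u,\theta) \in \cD$ with $u$ physical. For any quadratic term $n$,
\[
\|(\E \, n(h,h) - \overline{n})(t)\|_{L^2} \ls \ell(t), \qquad
\|\Delta_\mu(\E \, n(h,h) - \overline{n})\|_{L^2L^2} \lx \mu^{-1/2}\ell(1).
\]
\end{lemma}

\begin{proof}
Write $\rho = \rho(u)$. Say that an operator $Z$ has {\em size} $\ell$ if
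\[
\|\D^\sigma Z\D^{\sigma'}\|_{HS} \ls \la^{\frac72-\sigma-\sigma'}\ell
\qquad \text{for all } \sigma,\sigma' \in \R.
\]
Let $c_0(\rho)$ be obtained from $c_0$ by replacing the roots $\xi_0^\pm$ in
$\epsilon_\pm$ with the roots for the coefficients $a(0)+\rho$. Let
${\mathfrak a}(\rho)$ be the principal symbol of the corresponding system. Its
eigenvalues are imaginary, so
\begin{equation} \label{canc}
{\mathfrak a}(\rho)c_0(\rho) + c_0(\rho){\mathfrak a}(\rho)^* = 0.
\end{equation}
Let $c_0 + \rho c' + \rho^2c''$ be the Taylor polynomial of $c_0(\rho)$. Let $Q$
be a spectral cutoff to $\D \sim \la^{-1}$, equal to one near the supports of the
symbols. Put
\[
C^\flat = \la^5 \, Q\left(\Op(c_0+\la c_1) + \rho\Op(c') + \rho^2\Op(c'')\right)Q.
\]

A localized operator $B$ has kernel
$O(\la^{-3}(1+\operatorname{dist}(x,y)/\la)^{-\infty})$. Hence
\[
\|\rho B\|_{HS} \ls \la^{-3/2}\|\rho\|_{L^2}, \qquad
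\|[\rho,B]\|_{HS} + \|(T_\rho - \rho)B\|_{HS} \ls \la^{-1/2}\|\rho\|_{H^1}.
\]
Consider $\p_tC^\flat - \cA C^\flat - C^\flat\cA^*$, which has frequency
$\sim\la^{-1}$ on both sides. The terms that do not involve $u$ have total size
$\la$. The terms with $\p_t\rho$ or $\beta(u)$ have size $\ell(t)$. In the other
terms, with errors of size $\ell(t)$, we can replace $T_\rho$ by $\rho$, move all
factors of $\rho$ to the left, and keep only principal symbols. By (\ref{canc}),
what remains is cubic in $\rho$. It has size
$\la^{-1}\|\rho\|_{L^\infty}^2\|\rho\|_{L^2} \ls \ell(t)$, by (\ref{dom}). Also,
$C(0)-C^\flat(0)$ has size $\ell(0)$.

By Duhamel's formula, $C(t)-C^\flat(t)$ is an average of solutions of (\ref{cov})
that start at times $s \le t$ from operators of size $\ell(s)$. So it has size
$\ell(t)$. Taking two derivatives of its kernel and restricting to the diagonal
costs $\la^{-2-3/2}$, by Bernstein's inequality. This gives the first estimate
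for the contribution of $C-C^\flat$. Each of the solutions has norm
$\ls\la^{5/2}\ell(1)$ in $X\otimes X$, so (\ref{tens}) gives the second.

Finally, the commutator bound shows that the contribution of $C^\flat$ to
$\E\,n(h,h)$ is $\overline{n}$, plus smooth multiples of $\la$, $\rho$ and
$\rho^2$, plus a term of frequency $\ls\la^{-1}$ and $L^2$-norm $\ls\la\ell(t)$.
Its distance from $\overline{n}$ in $H^1$ is therefore $\ls\ell(t)$.
\end{proof}

\section{Initial data} \label{sec5}

In this section everything is evaluated at $t=0$, and we consider states whose
first component annihilates $\p_t$. Write the four constraint equations in
(\ref{con}), together with $\D V=0$, as $\Phi(\Psi)=0$. Expand
\[
\Phi(\Psi) = \Phi(0) + L\Psi + \Phi_2(\Psi,\Psi) + \ldots.
\]
The terms of $\Phi$ have the form of the right-hand side of (\ref{eq}), composed
in the gauge rows with fixed operators of order zero. The operator $L$ has order
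two on states. Its symbol is surjective: the Hamiltonian and momentum constraints
have their usual surjective symbols in $\Psi_{jk}$ and $\p_t\Psi_{jk}$,
respectively, while the gauge rows can be solved for $\p_t\Psi_{0a}$, which does
not appear in the constraints. Let $\cB$ be a real right parametrix of $L$, of
order $-2$. The symbol of $L$ annihilates $\epsilon_+\pi$.

Let $w_i$ be defined as in (\ref{w}), with an extra real factor $\chi_i(x,\xi)$
in the symbol. The finitely many functions $\chi_i$ are chosen below. Let
$\Phi^\flat(p,w)$ be the part of $2\Phi_2(p,w)$ in which both derivatives fall on
$w$; it involves only the components $p_{jk}$. Put
\begin{align} \label{Yin}
\Yin(p,\theta) & = w + y_1 + y_2, \\
y_1 & = \sum_i \theta_iw_i - \cB\left(Lw + \Phi^\flat(S_{c/\la}p,w)\right), \notag \\
y_2 & = -\cB\,\Pi\left(\Phi_2(w,w) - \E\,\Phi_2(w,w)\right). \notag
\end{align}
For fixed $(p,\theta)$ this is a centered field, and $y_1$ has frequency
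$\sim\la^{-1}$.

\begin{proposition} \label{data}
With probability tending to one as $\la\to0$, there are a real $\theta$ and a
smooth real state $p$ such that $\Psi = p + \Yin(p,\theta)$ satisfies (\ref{con}),
and
\[
\|(p,\theta)\| := |\theta| + \|p\|_{W^{5/4,4}} + \la^{1/2}\|p\|_{W^{2,4}} \lx \la,
\qquad \|\Psi\|_{H^{40}} \ls \la^{-40}.
\]
\end{proposition}

\begin{proof}
We measure sources by $\|F\|' = \|F\|_{W^{-3/4,4}} + \la^{1/2}\|F\|_{L^4}$.

Call $z = \la^{3/2}\re B\psi$ a {\em unit wave} if $B$ is localized. If $z$ and
$z'$ are unit waves then $\E \, zz'$ is a fixed smooth function plus $O(\la)$. By
the Poincar\'e inequality, $[zz' - \E\,zz']_{L^2} \ls \la^{3/2}$. Hence with
probability tending to one, the finitely many unit waves that appear below satisfy
\begin{equation} \label{zz}
\|z\|_{L^\infty} \lx 1, \qquad
\|\Delta_\mu(zz' - \E\,zz')\|_{L^\infty} \lx (\la\mu)^{3/2},
\end{equation}
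and their products are negligible at frequencies $\gg\la^{-1}$. It follows that
$y_2$, $\p y_2$ and $\p^2y_2$ have sup norms $\lx \la^{7/4}$, $\la$ and $1$,
respectively. When $(p,\theta)=0$, the same is true of $y = y_1+y_2$.

{\em The error at $(p,\theta)=0$.} By Section \ref{sec4},
$\Phi(0) + \E\,\Phi_2(w,w) = O(\la)$. By (\ref{zz}), the term
$S_{\mu_*}(\Phi_2(w,w) - \E\,\Phi_2(w,w))$ has norm
$\lx \la^{3/2}\mu_*^{3/4} + \la^2\mu_*^{3/2} \ls \la$. Every other term that
survives in $\Phi(w+y)$ is $\lx\la$ in $L^4$, except for $y\,\p^2w$. This is a
spatial derivative of $y\,\p w$, up to such terms, and
$\|y\,\p w\|_{W^{s,4}} \lx \la^{\frac74-s}$ for $0\le s\le1$. Thus
\begin{equation} \label{err0}
\|\Phi(\Yin(0,0))\|' \lx \la.
\end{equation}

{\em The derivative.} Suppose that $\|(p,\theta)\| \le \la^{1-\delta}$. Write
$\Psi = w+\Psi_1$. Let $p'+w'$ be the variation of $\Psi$ in a direction
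$(p',\theta')$ of norm one. Then $w'$ has frequency $\sim\la^{-1}$, and
\begin{gather*}
\|\Psi_1\|_{L^\infty} + \|\p\Psi_1\|_{L^4} + \la^{1/2}\|\p\Psi_1\|_{L^\infty}
+ \la\|\p^2\Psi_1\|_{L^4} \lx \la^{1-\delta}, \\
|w'|_\infty + \|p'\|_{L^\infty} + \|\p p'\|_{L^4}
+ \la^{1/2}\left(\|\p p'\|_{L^\infty} + \|\p^2p'\|_{L^4}\right) \lx 1.
\end{gather*}
Apart from $Lp'$, the variation of $\Phi(\Psi)$ has four kinds of terms.
\begin{enumerate}
\item[(a)] The term $\Phi^\flat(p',w)$. It cancels against part of $Lw'$, leaving
$(p'-S_{c/\la}p')\p^2w$. This is $\lx\la^{1/2}$ in $L^4$.
\item[(b)] The terms $\theta_i'Lw_i$, $p'\p w$, $\p p'\p w$, $p'\p^2\Psi_1$,
$\Psi_1\p^2w'$ and $p'\Psi_1\p^2w$, with coefficients frozen at $\Psi=0$. They are
$\lx\la^{-\delta}$ in $L^4$. In each of them the last factor is a spatial
divergence; for $Lw_i$ and $\p w$, it is the divergence of a field of size $\la$.
Moving this derivative outside shows that they are $\lx\la^{1/2}$ in $W^{-1,4}$.
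\item[(c)] The term $2\Phi_2(w,w')$, and $p'$ times a quadratic term in $w$. In
the gauge rows these are $\D$ applied to quantities of size $\la$, and they obey
the bounds in (b). In the constraint rows we commute $p'$ past the operators in
(\ref{Yin}), with an error $\lx\la$ in $L^4$. This leaves products $p'zz'$ and
$\theta_i'zz'$, where $z$ and $z'$ are unit waves. By (\ref{zz}), $zz'-\E\,zz'$ is
the divergence of a field of size $\lx\la$, plus a term of that size. So its
contribution also obeys the bounds in (b).
\item[(d)] All other terms. They are $\lx\la^{\frac12-\delta}$ in $L^4$.
\end{enumerate}
By interpolation, the derivative is within $\la^{1/3}$, in operator norm, of
\[
{\mathbb L}(p',\theta') = Lp' + L_0p' + \sum_i\theta_i'b_i.
\]
Here $L_0$ is a smooth bundle map from the components $p'_{jk}$ to the constraint
rows, and $b_i = -2T_{\chi_if}(\p_t,\cdot)$. The operator ${\mathbb L}$ is
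independent of $\la$.

{\em Surjectivity.} It is enough to consider the constraint rows. An element of
the cokernel of $L+L_0$ is a smooth vector field $\phi\,\p_t + Z$ along $\Sigma$.
As for Killing initial data, the adjoint equations express ${\mathcal L}_Z\gamma$
linearly in terms of $(\phi,Z)$, and $\nabla^2\phi$ linearly in terms of the
$1$-jet of $(\phi,Z)$. The term $L_0$ does not affect this form. The $1$-jet
therefore satisfies a linear ODE along any curve. So the cokernel is finite
dimensional, and an element that vanishes on an open set is zero. An element
orthogonal to $T_{\chi f}(\p_t,\cdot)$ for every $\chi$ is annihilated by each
null covector in the nonempty open set $\{f>0\}$. Hence it is zero. Since $L_0$
does not depend on the $\chi_i$, we can choose finitely many $\chi_i$ so that
${\mathbb L}$ is surjective. It then has a pseudodifferential right inverse,
which is bounded from $W^{s,4}$ to $W^{s+2,4}$ for all $s$.

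The contraction principle and (\ref{err0}) now give a solution $(p,\theta)$ in the
range of this right inverse, with $\|(p,\theta)\|\lx\la$. The fixed point equation
is elliptic in $p$, since $\Psi$ is uniformly small and lies in $C^{1,1/4}$. So $p$
is smooth. By Moser's inequalities,
\[
\|\Psi\|_{H^{40}} \ls \la^{-40} + \|\Psi\|_{L^\infty}\|\Psi\|_{H^{40}}
+ (1+\|\p\Psi\|_{L^\infty})\|\Psi\|_{H^{39}}.
\]
The last claim follows by interpolation.
\end{proof}

\section{The oscillating part of the metric} \label{sec6}

In this section we solve the high-frequency part of (\ref{eq}) on a frozen
background, and estimate what is left over.

Fix a deterministic $(u,\theta)\in\cD$. Let $\cN_u(Y)$ consist of the terms of
degrees two and three in the Taylor expansion, in $Y$, of
\begin{equation} \label{Nu}
(a(u+Y)-a(u))\p^2Y + F_2(u+Y)(\p Y,\p Y) + (F_1(u+Y)-F_1(u))\p Y.
\end{equation}
Then $\cN_u(Y) = N(Y,Y)+\cN'_u(Y)$, where $\cN'_u(Y)$ is a sum of terms
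\begin{equation} \label{Nprime}
(c(u)-c(0))\,n(Y,Y) \qquad \text{and} \qquad c(u)\,Y\,n(Y,Y).
\end{equation}
Its derivative in $Y$ is denoted by $d\cN'_u(Y)$. Define centered fields by
$Y_0=h$ and
\begin{equation} \label{pic}
Y_{k+1} = \cU\,\Yin(u(0),\theta) + R\,\Pi\left(\cN_u(Y_k)-\E\,\cN_u(Y_k)\right).
\end{equation}
Put $W_k=Y_k-h$. With $k_*=\lceil30/\delta\rceil$, and for $\tau\in[0,1]$, put
\begin{gather*}
Y=Y_{k_*+1}, \qquad \fn=\cN_u(Y_{k_*}), \\
m=F_0(0)+\E\,\fn, \qquad
e^\tau=R_0\left(1_{t\le\tau}S_{\mu_*}(\fn-\E\,\fn)\right).
\end{gather*}
These are all holomorphic in $(u,\theta)$, and depend causally on $u$.

The coefficients $c(u)$ vary on the scale $\la$, and $\cU$ is bounded on every
$H^\sigma$. By induction, for all $\sigma\ge0$,
\[
\la^\sigma\|Y_k\|_{X^\sigma}+\mu_*^\sigma\|Y_k\|_{X^{-\sigma}}
\ls\la^{-C}(1+|\omega|)^C
\]
with $C$ independent of $\sigma$, and similarly for $DY_k$. So up to negligible
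terms, $Y_k$ and $DY_k$ have frequencies in $\cI$, and $\cN_u(Y_k)$ has
frequencies at most $\la^{-1-\eta}$.

\subsection{Fluctuations}

\begin{proposition} \label{fluc}
For $1\le\sigma\le3$, the following hold in high moments:
\begin{gather}
\sup_t|Y|_8\ls1, \qquad \big\||Y|_\infty\big\|_{L^2(0,1)}\ls\sqrt{\log(1/\la)},
\label{Yb} \\
\|\cN_u(Y)-\fn\|_{L^\infty H^1}\ls\la^{10}, \label{Yd} \\
\sup_\tau\|e^\tau\|_{X_0^\sigma}\lx\la^{3/2}\mu_*^\sigma, \qquad
\sup_\tau\|e^\tau\|_{L^\infty L^\infty}\lx\la^{7/6}. \label{eb}
\end{gather}
\end{proposition}

\begin{proof}
{\em The linear wave.} By (\ref{Dh}), at each point $\D^jh$ is Gaussian with
standard deviation $\ls\la^{1-j}$. So $\E|h(t)|_8\ls1$ and
$\E|h(t)|_\infty^2\ls\log(1/\la)$. As a function of $\omega$, the quantity
$|h(t)|_8$ has Lipschitz constant $\ls\la^{3/8}$, by Bernstein's inequality. The
$L^2$-norm of $|h|_\infty$ has Lipschitz constant $\lx\la^{1/2}$, by (\ref{str}).
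Both are smaller than $q^{-1/2}$. By (\ref{G2}), $h$ satisfies (\ref{Yb}).

{\em The data.} From (\ref{Yin}),
\begin{equation} \label{Dy}
\|Dy_1\|_{H^{1/2}}\ls\la^2\left(\la+|\theta|+\|u(0)\|_{L^\infty}\right), \qquad
\|\Delta_\mu Dy_2\|_{H^{1/2}}\ls\la^{3/2}\mu^{-1}|w|_8.
\end{equation}
For the second bound, note that if $v\in\R^d$ is a unit vector then
$\Phi_2(w,Dw\,v)$ has $L^{8/5}$-norm $\ls\la^{3/2}|w|_8$, and apply Bernstein's
inequality. Only frequencies $\mu\gtrsim\mu_*$ occur in $y_2$.

{\em The induction.} We claim that for $k\le k_*+1$, in high moments,
\begin{equation} \label{DW}
\|DW_k\|_X\lx\la^{2+\delta}.
\end{equation}
This is trivial for $k=0$. Assume it for $k$. Then $\|DY_k\|_X\ls\la^2$. White
noise on $X$ satisfies $\E\|\Delta_\mu{\mathcal G}\|_{L^\infty L^\infty}\lx\mu$.
So (\ref{G1}), Bernstein's inequality and (\ref{str}) give, for $\mu\in\cI$,
\[
\|\Delta_\mu W_k\|_{L^\infty L^8}+\|\Delta_\mu W_k\|_{L^2L^\infty}
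\lx\la^{2+\delta}\left(\mu+\sqrt q\,\mu^{5/8}\right)\lx\la^{1+\delta}.
\]
Hence $Y_k$ satisfies (\ref{Yb}).

Let $v\in X$ have norm one and frequencies in $\cI$. The $L^\infty L^2$-norms of
$v$, $\p v$ and $\p^2v$ are $\lx\la^{1/4}$, $\la^{-1/2}$ and $\la^{-3/2}$,
respectively. Thus $\|n(Y_k,v)\|_{L^2}\lx\la^{-3/4}|Y_k|_\infty$. Each term of
$d\cN'_u(Y_k)v$ is either such an expression times a factor bounded by $|u|+|Y_k|$,
or is of the form $v\,\p Y_k\p Y_k$. Since
$\sup_t|Y_k|_\infty\lx\la^{-3/8}$, we obtain
\begin{equation} \label{dN1}
\|d\cN'_u(Y_k)\|_{X\to L^2L^2}\lx\la^{-1/8}.
\end{equation}
Together with (\ref{duh}) and Lemma \ref{rand}(1), this gives
\begin{equation} \label{contr}
\|R\,\Pi\,d\cN_u(Y_k)\|_{X\to X}\lx\la^\delta+\mu_*^{-1/2}\la^{-1/8}\lx\la^\delta.
\end{equation}
Differentiate (\ref{pic}) in $\omega$, and use (\ref{Dy}), (\ref{contr}) and
H\"older's inequality. This proves (\ref{DW}) for $k+1$, and so (\ref{Yb}) holds.

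The bound (\ref{contr}) also holds at convex combinations of $Y_{k-1}$ and $Y_k$.
Since $\|Y_1-Y_0\|_X\ls1$ by (\ref{DW}) and Pisier's inequality, we get
$\|Y_{k+1}-Y_k\|_X\lx\la^{k\delta}$. This implies (\ref{Yd}).

{\em The low frequencies.} In a fixed moment, (\ref{G1}) gives
$\sup_t|Y_k|_\infty\lx1$. By (\ref{dom2}), the first component of $u$ is
$\ls\la^{4/5}$ in $L^2L^\infty$. So in a fixed moment, (\ref{dN1}) improves to
\begin{equation} \label{dN2}
\|d\cN'_u(Y_k)\|_{X\to L^2L^2}\lx\la^{1/20}.
\end{equation}
The Poincar\'e inequality gives $[Y_k]_X\ls\la^2$. If $\phi$ is a fixed unit
vector in $L^2L^2$, then (\ref{hs}) and (\ref{tens}) imply that in a fixed moment,
\begin{equation} \label{onesided}
\left\|\langle\Delta_\mu N(Y_k,\cdot),\phi\rangle\right\|_{X^*}
\lx\la^{-1/2}\mu^{-1/2}.
\end{equation}
Applying the Poincar\'e inequality again, we find that for $\mu\le\la^{-1-\eta}$,
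\begin{equation} \label{weak}
\left[\Delta_\mu\left(\cN_u(Y_k)-\E\,\cN_u(Y_k)\right)\right]_{L^2L^2}
\lx\la^{3/2}\mu^{-1/2}.
\end{equation}

Let $e^\tau_\mu$ be the part of $e^\tau$ whose source has frequency $\mu\ls\mu_*$.
By (\ref{weak}) and Lemma \ref{rand}(2),
$\E\|e^\tau_\mu\|_{X_0^\sigma}\lx\la^{3/2}\mu^\sigma$. By Lemma \ref{rand}(1) and
(\ref{dN1}), in high moments,
\[
\|De^\tau_\mu\|_{X_0^\sigma}\lx\la^{3/2}\mu^{\sigma-\frac32}.
\]
Now (\ref{G2}) gives the first bound in (\ref{eb}), since
$\sqrt q\,\mu^{\sigma-3/2}\ls\mu_*^\sigma$. The space $X_0^{3/2+\eta}$ embeds in a
H\"older space, so its white noise is bounded. Then (\ref{G1}) gives
$\|e^\tau_\mu\|_{L^\infty L^\infty}\lx\la^{3/2}\sqrt q$, which is the second bound.
The supremum over $\tau$ is free, as noted in Section \ref{sec2}.
\end{proof}

\subsection{The mean}

\begin{proposition} \label{mean}
Suppose in addition that $u$ is physical and that
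$|\theta|+\|u(0)\|_{L^\infty}\lx\la$. Then
\[
\|m(t)\|_{L^2}\ls\ell(t)+\ell'(t), \qquad
\|\Delta_\mu m\|_{L^2L^2}\lx\mu^{-1/2}\ell(1),
\]
for some function $\ell'$ with $\|\ell'\|_{L^2(0,1)}\lx\la$.
\end{proposition}

\begin{proof}
All moments in this proof are fixed. Write $W=W_{k_*}$. From (\ref{weak}), Lemma
\ref{rand}(2) and (\ref{Dy}),
\begin{equation} \label{Wb}
[W]_{X^{3/2}}+\|W\|_{L^2(\Omega;X^0)}\lx\la^{3/2}.
\end{equation}

Let $W'=(\E\,DW)\omega$ be the projection of $W$ onto the linear functions of
$\omega$. We claim that
\begin{equation} \label{W1}
\|W'\|_{L^2(\Omega;X^1)}\lx\la.
\end{equation}
We first show by induction that for each fixed unit vector $v\in\R^d$,
\begin{equation} \label{DWv}
\|DW_k\,v\|_{L^2(\Omega;X)}\lx\la^{5/2}.
\end{equation}
For the contribution of $y_1$ this is (\ref{Dy}). The source of $Dy_2\,v$ is a sum
of products $z\phi$, where $z$ is a unit wave and $\phi$ is deterministic with
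$\|\phi\|_{L^2}\ls\la^{3/2}$. By (\ref{hs}),
$\E\|\Delta_\mu(z\phi)\|_{L^2}^2\ls\la^6\mu^3$. So $y_2$ contributes $\lx\la^3$.
Next, $Dh\,v$ is deterministic, has frequencies at least $\la^{-1+\eta}$, and has
norm $\ls\la^2$ in $X$. By (\ref{hs}) and Lemma \ref{tri}, the term
$R\,\Pi N(Y_k,Dh\,v)$ contributes $\lx\la^2\la^{-3/2}\la^2$. The term
$R\,\Pi\,d\cN'_u(Y_k)Dh\,v$ contributes
$\lx\mu_*^{-1/2}\la^{4/5}\la^{3/2}\le\la^{5/2}$. The term with $DW_k\,v$ is
handled by (\ref{contr}). This proves (\ref{DWv}).

Since $Y_k$ is centered, only the cubic part of $\cN_u$ contributes to
$\E\,d\cN_u(Y_k)Dh\,v$. Its $L^2L^2$-norm is $\lx\la^{5/2}$. By (\ref{dN2}),
(\ref{onesided}) and (\ref{DWv}),
\[
\left\|\Delta_\mu\E\,d\cN_u(Y_k)DW_k\,v\right\|_{L^2L^2}\lx\la^2\mu^{-1/2}.
\]
Hence the source of $W'$ has weak norm $\lx\la^2\mu^{-1/2}$ at frequency $\mu$.
By Lemma \ref{rand}(2), it contributes $\lx\la^2\mu\lx\la$ to (\ref{W1}). The data
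of $W'$ are $y_1$. By (\ref{Dy}) and the hypothesis, they also contribute
$\lx\la$. This proves (\ref{W1}).

For a quadratic term $n$, we have
\[
\E\,n(Y_{k_*},Y_{k_*})=\E\,n(h,h)+2\E\,n(h,W')+\E\,n(W,W).
\]
Apply (\ref{hs}) and (\ref{tens}) to the last two terms. In the middle term, put
$W'$ in $X^1$ and $h$ in $X$. In the last term, put the factor of lower frequency
in $X^0$ and the other in $X^{3/2}$. In both cases the tensor has norm $\lx\la^3$,
and the operator in (\ref{tens}) has norm $\lx\la^{-2}\mu^{-1/2}$. So at frequency
$\mu$, these two terms are $\lx\la\mu^{-1/2}$ in $L^2L^2$. With Lemma \ref{loop},
this shows that $\E\,n(Y_{k_*},Y_{k_*})-\overline{n}$ satisfies the two bounds
that are claimed for $m$. By (\ref{isaac}), this takes care of
$F_0(0)+\E\,N(Y_{k_*},Y_{k_*})$.

It remains to treat (\ref{Nprime}). The function $(c(u)-c(0))\overline{n}$ has
$H^1$-norm $\ls\ell(t)$. The rest of the first term in (\ref{Nprime}) is a
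function that was just estimated, times a factor $O(\la^{2/3})$, and
$\la^{2/3}\le\mu^{-1/2}$ at the relevant frequencies. For the second term,
$\E\,h\,n(h,h)=0$. By (\ref{Wb}), $\p^jW$ has pointwise moments
$\lx\la^{\frac32-j}$. So the second term has expectation
$\lx\la^{3/2}\lx\la\mu^{-1/2}$.
\end{proof}

\subsection{Uniformity in the background}

So far, $u$ has been deterministic. Let $\cH$ be the Hilbert space of pairs
$(u,\theta)$, where $u$ has spectrum in $\{\D\le2/\la\}$, with
\[
\|(u,\theta)\|_{\cH}^2=\la^{-2-4\delta}\|u\|_{X_0^{31/20}}^2+\la^{-3/2}|\theta|^2.
\]
Let $\cK$ be the set of elements of $\frac12\cD$ whose $\cH$-norm is at most
$\sqrt q$.

\begin{lemma} \label{unif}
Let $F(x,\omega)$ be a field with values in a complex Banach space, which is
holomorphic in $x\in\cD$. Then
\[
\Big\|\sup_{x\in\cK}\|F(x,\cdot)\|\Big\|_{L^q(\Omega)}
\ls\sup_{x\in\cD}\|F(x,\cdot)\|_{L^q(\Omega)}.
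\]
\end{lemma}

\begin{proof}
Let $\zeta$ be complex white noise on $\cH$, independent of $\omega$. Since
$X_0^{31/20}$ embeds in a H\"older space, $\zeta$ is continuous. With probability
at least $\frac12$, it lies in
\[
{\mathcal Z}=\left\{(u,\theta):\|u\|_{L^\infty L^\infty}\le\la^{1+\frac32\delta},
\ |\theta|\le\la^{7/10}\right\}.
\]
The set ${\mathcal Z}$ is invariant under multiplication by the closed unit disk.
By Bernstein's inequality, it lies in $\frac12\cD$. Hence $x+{\mathcal Z}\subset\cD$
for $x\in\cK$. The law of $\zeta$ is invariant under the unit circle, so the mean
value property gives
\[
F(x,\omega)=\E_\zeta\left(F(x+\zeta,\omega)\mid\zeta\in{\mathcal Z}\right).
\]
By the Cameron--Martin theorem \cite{Bogachev}, the law of $x+\zeta$ has a density
with respect to the law of $\zeta$, whose $L^{q/(q-1)}$-norm is at most
$\exp(C\|x\|_{\cH}^2/q)\ls1$. By H\"older's inequality,
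\[
\|F(x,\omega)\|\le2\,\E_\zeta\,\|(1_{\cD}F)(x+\zeta,\omega)\|
\ls\left(\E_\zeta\,\|(1_{\cD}F)(\zeta,\omega)\|^q\right)^{1/q}.
\]
The right-hand side does not depend on $x$. Take its $L^q(\Omega)$-norm and apply
Fubini's theorem.
\end{proof}

None of the norms in Proposition \ref{fluc} depend on $u$. By Lemma \ref{unif}
and Chebyshev's inequality, with probability tending to one, the bounds
(\ref{Yb})--(\ref{eb}) hold simultaneously for all $(u,\theta)\in\cK$.

\section{Proof of Theorem \ref{main}} \label{sec7}

Fix an $\omega$ with $|\omega|\le\la^{-2}$ for which Proposition \ref{data} holds,
and for which (\ref{Yb})--(\ref{eb}) hold on all of $\cK$. From now on $Y$, $\fn$,
$\E\,\fn$, $m$ and $e^\tau$ denote the functionals of $(u,\theta)$ from Section
\ref{sec6}. In particular, expectations are taken before a value of $u$ is
substituted.

Let $\Psi$ be the maximal smooth solution of (\ref{eq}) with the data of
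Proposition \ref{data}. Define $r$ by
\begin{equation} \label{volt}
\Psi=Y[S_{1/\la}r,\theta]+r, \qquad r(0)=p.
\end{equation}
For fixed $\la$, this is a Volterra integral equation with a locally Lipschitz
nonlinearity. It has a unique real solution, smooth in space, for as long as
$\Psi$ exists and $r$ stays uniformly small. Given a time $\tau$ in the interval
of existence, continue $r|_{[0,\tau]}$ to $[0,1]$ by solving $Pr=0$. Put
$u=S_{1/\la}r$ and $\kappa=\la^{-20\delta}$. We make the bootstrap assumptions
\begin{gather}
\|r\|_{L^\infty H^1}\le\la^{1-2\delta}, \qquad
\|r\|_{L^\infty H^2}\le\la^{\frac12-3\delta}, \label{B1} \\
\|(1-S_\kappa)r\|_{L^2L^\infty}\le\la^{1+2\delta}, \qquad
\|\p r\|_{L^2L^\infty}\le\la^{2\delta}, \qquad
\|u\|_{X_0^{31/20}}\le\la^{69/100}. \label{B2}
\end{gather}
The left-hand sides are continuous in $\tau$. We will improve each bound by a
positive power of $\la$. When $\tau=0$ the function $r$ is the free wave with data
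$p$, and the same estimates show that the assumptions hold.

\subsection{The equation for the remainder}

We first check that $(u,\theta)\in\cK$. By (\ref{B1}) and interpolation,
$\|r\|_{L^\infty L^\infty}\ls\la^{\frac34-\frac52\delta}$. Also, $S_\kappa r$ has
spacetime $C^1$-norm $\ls\kappa^{3/2}\la^{1-2\delta}=\la^{1-32\delta}$. Let $u_0$
be its mollification in time at the scale $\la^{40\delta}$. Then
\[
\|S_\kappa r-u_0\|_{C^0}\ls\la^{1+8\delta}, \qquad
\|u_0\|_{C^{k_0}}\ls\la^{1-32\delta-40k_0\delta}.
\]
With (\ref{B2}), this gives $(u,\theta)\in\frac12\cD$. Its $\cH$-norm is
$\ls\la^{-\frac{31}{100}-2\delta}$, which is less than $\sqrt q$. So
(\ref{Yb})--(\ref{eb}) and Proposition \ref{mean} apply.

Put $A(t)=1+|Y|_\infty+\|\p r\|_{L^\infty}$. On $[0,\tau]$,
\begin{equation} \label{A}
\|\Psi\|_{L^\infty}\ls\la^{5/8}, \qquad \|\p\Psi\|_{L^\infty}\ls A, \qquad
\|A\|_{L^2}\ls\sqrt{\log(1/\la)}.
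\end{equation}
In particular, $\exp(C\int A)\lx1$. The standard energy estimates for (\ref{eq})
\cite{Taylor} give $\|\Psi\|_{H^{40}}\lx\la^{-40}$. Hence
\begin{equation} \label{tail}
\|r\|_{L^\infty H^{40}}\lx\la^{-40}.
\end{equation}

By (\ref{pic}), $P_uY=\Pi(\fn-\E\,\fn)$. Subtracting this from (\ref{eq}), we
find that on $[0,\tau]$,
\begin{equation} \label{req}
Pr=m+S_{\mu_*}(\fn-\E\,\fn)+\rho(\Psi)\p^2r+\cE,
\end{equation}
where $\cE$ is the sum of
\begin{enumerate}
\item[(a)] $(\rho(r)-T_{\rho(u)})\p^2Y+(\beta(r)-T_{\beta(u)})\p Y$,
\item[(b)] $\cN_r(Y)-\cN_u(Y)$ and $\cN_u(Y)-\fn$,
\item[(c)] the quartic Taylor remainder of (\ref{Nu}), with $r$ in place of $u$,
\item[(d)] terms $\p r\,\p r$, $Y\p r\,\p Y$, $\Psi\,\p r$ and $\Psi^2$, with
coefficients that are smooth in $(r,Y)$.
\end{enumerate}
We claim that on $[0,\tau]$,
\begin{equation} \label{Eb}
\|\cE\|_{L^2L^2}+\|\rho(\Psi)\p^2r\|_{L^2L^2}\ls\la^{\frac54-6\delta}, \qquad
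\|\cE\|_{H^1}\ls A\left(\|r\|_{H^2}+\la^{1/2}\right).
\end{equation}

For (a), decompose $\p^2Y$ and $\p Y$ dyadically. For $j\in\{0,1\}$,
\begin{align*}
\|\rho(r)-S_{c\mu}\rho(u)\|_{H^j}&\ls(\mu^{-1}+\la)^{2-j}\|r\|_{H^2}, \\
\|\beta(r)-S_{c\mu}\beta(u)\|_{H^j}&\ls(\mu^{-1}+\la)^{1-j}\|r\|_{H^2}.
\end{align*}
By (\ref{bern}), the $\mu$-th term has $H^j$-norm
$\ls\la\mu^j(1+\la\mu)^{-2}|Y|_\infty\|r\|_{H^2}$. The sum is
$\lx\la A\|r\|_{H^2}$ when $j=0$, and is $\ls A\|r\|_{H^2}$ when $j=1$.

For (b), use (\ref{Yd}) together with
$\|r-u\|_{W^{j,4}}\ls\la^{\frac54-j}\|r\|_{H^2}$ and
$\|n(Y,Y)\|_{W^{j,4}}\ls\la^{-j}$. In (c) there are four factors of $Y$ with at
most two derivatives among them. Putting each factor in $L^8$ gives $O(\la^2)$ in
$L^2$ and $O(\la A)$ in $H^1$.

In (d), $\|\p r\|_{L^4}^2\ls\|r\|_{H^1}^{1/2}\|r\|_{H^2}^{3/2}\le\la^{\frac54-6\delta}$.
The other three terms are $\ls A\la^{\frac58+1-2\delta}$ in $L^2$. After one
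differentiation, the first three terms are $\ls A\|r\|_{H^2}$ in $L^2$. For
$Y\p r\,\p Y$, we put $\p r$ in $L^4$ and both factors of $Y$ in $L^8$, unless the
derivative falls on $\p r$. The term $\Psi^2$ is $\ls\la^{5/8}$ in $H^1$. Finally,
$\|\rho(\Psi)\|_{L^2L^\infty}\ls\la^{\frac34-\frac52\delta}$. This proves
(\ref{Eb}).

\subsection{Improving the bounds}

Put $r'=r-e^\tau$. It has data $p$, and on $[0,1]$ it satisfies
\begin{equation} \label{rp}
Pr'=1_{t\le\tau}\left(m+\rho(\Psi)\p^2r+\cE\right).
\end{equation}
The energy estimate for $P$, with (\ref{eb}), (\ref{Eb}) and Propositions
\ref{data} and \ref{mean}, gives
\[
\ell(t)\ls\la+\sup_{s\le t}\|r(s)\|_{H^1}\ls\la^{1-\delta-C\eta}+\int_0^t\ell(s)\,ds.
\]
By Gronwall's inequality, $\|r\|_{L^\infty H^1}\lx\la^{1-\delta}$. Proposition
\ref{mean} then gives
\[
\|m\|_{L^2H^{1/2}}\lx\la^{1-\delta}, \qquad \|m\|_{L^2H^1}\lx\la^{\frac12-\delta}.
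\]

For the $H^2$-bound, write (\ref{rp}) on $[0,\tau]$ as
\[
\left(P-\rho(\Psi)\p^2\right)r'=m+\cE+\rho(\Psi)\p^2e^\tau.
\]
By (\ref{eb}) and (\ref{A}), the last term has $H^1$-norm
$\ls A\|e^\tau\|_{H^2}+\la^{5/8}\|e^\tau\|_{H^3}\lx A\la^{\frac12-2\delta}$.
The $H^2$ energy estimate for the operator on the left has growth rate $\ls A$.
Using (\ref{Eb}) and Gronwall's inequality, we get
$\|r\|_{L^\infty H^2}\lx\la^{\frac12-2\delta}$. This improves (\ref{B1}).

Next, (\ref{duh}) and (\ref{rp}) give
\begin{equation} \label{env}
\|\Delta_\mu r'\|_{X_0^1}\lx\min\left(\la\mu^{-1/4},\la^{1/2}\mu^{-1}\right)
+\la^{1-\delta}\mu^{-1/2}+\la^{\frac54-6\delta}.
\end{equation}
The three terms come from $p$, from $m$ and from (\ref{Eb}), respectively. For
$\mu\le\la^{-9/8}$ we combine (\ref{env}) with (\ref{str}) and (\ref{eb}). For
larger $\mu$ we use (\ref{tail}) and Bernstein's inequality. The result is
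\[
\|(1-S_\kappa)r\|_{L^2L^\infty}\lx\la^{1+5\delta}, \qquad
\|\p r\|_{L^2L^\infty}\lx\la^{\frac18-6\delta}, \qquad
\|u\|_{X_0^{31/20}}\lx\la^{\frac7{10}-6\delta}.
\]
This improves (\ref{B2}), provided that $\eta$ and then $\la$ are small.

So (\ref{B1}) and (\ref{B2}) hold throughout the interval of existence. By
(\ref{A}), $\Psi$ stays uniformly small and $\p\Psi$ stays in $L^1L^\infty$. The
continuation criterion for quasilinear wave equations \cite{Taylor} shows that
$\Psi$ is smooth on all of $[0,1]\times\Sigma$. By (\ref{B1}) and (\ref{tail}),
$\|\p r\|_{L^\infty L^8}\ls\|r\|_{L^\infty H^{17/8}}\ls1$. With (\ref{Yb}) and
(\ref{A}), we conclude that
\[
\|\Psi\|_{L^\infty L^\infty}\ls\la^{5/8}, \qquad \|\p\Psi\|_{L^\infty L^8}\ls1.
\]
As explained in Section \ref{sec2}, the metric $g_\la=g+\Psi$ is Ricci-flat on
$U$. This proves Theorem \ref{main}. \qed

\section{Discussion} \label{sec8}

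The construction succeeds with probability tending to one. In this sense the
Einstein--massless Vlasov system describes a typical vacuum spacetime filled with
short gravitational waves of a given power spectrum, on any fixed time interval
on which the Vlasov solution is smooth. When the Cauchy surfaces are compact, the
vacuum metrics are defined on entire time slabs.

\begin{example} \label{geon}
Brill and Hartle \cite{BH} argued formally that a shell of gravitational radiation
can be held together by its own gravity. Andr\'easson, Fajman and Thaller
\cite[Theorem 3.2]{AFT} constructed static, spherically symmetric, asymptotically
flat solutions of (\ref{EV}) on $\R\times\R^3$, in which the matter occupies a
compact shell. Their particles stay in the shell forever, and so the trajectories
have conjugate points.

By taking large exponents in the ansatz of \cite{AFT}, one obtains such solutions
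with any finite degree of smoothness. Smooth the initial density, keeping it
spherically symmetric and even in the momentum. The constraints then reduce to an
integration for the mass function. The momenta stay in a compact set away from
zero, so the usual Cauchy stability applies, and the resulting smooth solutions
approximate the static one on compact sets. By Theorem \ref{main}, for any time
$T$ and any ball $B\subset\R^3$, there are smooth vacuum metrics on $[0,T]\times B$
that are arbitrarily $C^0$-close to the static shell. These are gravitational geons
with arbitrarily long lifetimes.
\end{example}

Several problems remain. Our metrics satisfy
$\|\p g_\la\|_{L^2L^\infty}\ls\sqrt{\log(1/\la)}$, but a Gaussian wave does not
have uniformly bounded first derivatives. Burnett's pointwise bound would require
a different ensemble. We have used the smoothness of $f$, and so have not treated
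measure-valued Vlasov fields such as a null dust with caustics. Finally, we
approximate on compact sets. In \cite{Lott}, a single vacuum spacetime produces
its matter as a rescaling limit at future infinity. It would be interesting to
know which self-similar solutions of (\ref{EV}) arise in that way.

\end{document}
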